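\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,parskip}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cp}[1]{\mathbb{CP}^{#1}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Av}{\operatorname{Av}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\title{Monodromy, polynomial convexity, and unbounded Lagrangian embeddings in projective threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Only finitely many types of Wahl singularity have Milnor fibres which embed symplectically in a given canonically polarised surface with $p_g>0$. We show that this kind of boundedness fails for threefolds. For each $g$, every smooth hypersurface of sufficiently high degree in $\cp{4}$ contains Lagrangian copies of \emph{all} closed orientable 3-manifolds of Heegaard genus at most $g$. In particular, a single threefold with its canonical symplectic form contains every lens space and every spherical space form. It therefore contains the Milnor fibres of infinitely many canonical singularities, almost none of which occur in its stable degenerations. We also exhibit a simply-connected Calabi--Yau threefold containing every lens space. The key point is that one hypersurface can carry a family of polynomially convex surfaces whose monodromy is the whole mapping class group.
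\end{abstract}

\section{Introduction}

\subsection{Setting and results}

When a smooth projective variety $X$ degenerates and acquires an isolated singularity, the Milnor fibre of that singularity embeds symplectically in $X$. If $K_X$ is ample then the stable degenerations of $X$ form a bounded family \cite{Alexeev,HMX}, so only finitely many topological types of singularity arise in them. One would like to know whether this finiteness is already a property of the symplectic manifold $X$.

For Wahl singularities of surfaces, it is. Evans and Smith \cite{ES} proved that a symplectic 4-manifold with $b^+>1$ and $[\omega]=K_X$ contains the rational homology ball $B_{p,q}$ for only finitely many $(p,q)$. Their bound is close to the algebraic one of Rana and Urz\'ua \cite{RU}. Evans and Urz\'ua \cite{EU} then embedded infinitely many $B_{p,q}$ in a quintic surface, but to do so they had to move $[\omega]$ away from the canonical class.

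In this paper we show that, one dimension higher, unboundedness occurs for the canonical form itself, and on a much larger scale.

\begin{Theorem}\label{thm:main}
For every $g\geq 1$ there is an integer $d(g)$ with the following property. Let $X\subset\cp{4}$ be a smooth hypersurface of degree at least $d(g)$, equipped with the Fubini--Study form. Then every closed orientable 3-manifold of Heegaard genus at most $g$ admits a Lagrangian embedding in $X$.
\end{Theorem}

In degree $d\geq 6$ we have $K_X=\mathcal{O}_X(d-5)$, so the form represents $K_X$ after rescaling. Already for $g=2$, the list includes all lens spaces, all spherical space forms, and hyperbolic manifolds of arbitrarily large volume.

The link with singularities is as follows. Let $\Gamma\subset SO(4)$ be a finite group acting freely on $S^3$, and define the \emph{quotient node}
\[N_\Gamma=\{z_1^2+z_2^2+z_3^2+z_4^2=0\}/\Gamma.\]
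This is an isolated Gorenstein canonical singularity; for cyclic $\Gamma$ it is called a hyperconifold \cite{Davies}. Its smoothing $\{\sum z_i^2=s\}/\Gamma$ has Milnor fibre $T^*(S^3/\Gamma)$. Like a Wahl singularity, it is a quotient of a hypersurface singularity by a group acting freely on the Milnor fibre. As usual, an embedding of a Milnor fibre means an embedding of some neighbourhood of its Lagrangian skeleton.

\begin{Corollary}\label{cor:nodes}
Let $X\subset\cp{4}$ be a smooth hypersurface of degree at least $\max(6,d(2))$, with its canonical symplectic form. The Milnor fibre of every quotient node embeds symplectically in $X$. Only finitely many quotient nodes occur on stable degenerations of $X$.
\end{Corollary}

Thus symplectic embeddings of Milnor fibres place no restriction at all on these singularities, although algebraic geometry excludes almost all of them. We also give an explicit example with trivial canonical class.

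\begin{Theorem}\label{thm:cy}
Let $C\to\cp{1}$ be the genus two fibration on the double cover of $\cp{1}\times\cp{1}$ branched along a general curve of bidegree $(6,2)$. Its relative compactified Jacobian $J$ is a simply-connected Calabi--Yau threefold. There is a K\"ahler form on $J$ for which every lens space $L(p,q)$ admits a Lagrangian embedding.
\end{Theorem}

\begin{Remark}
Lagrangian lens spaces have been constructed by Mikhalkin in toric threefolds \cite{Mikhalkin}, by Mak and Ruddat in mirror quintics \cite{MR}, and by Smith and Wemyss in plumbings \cite{SW}. Infinite families of topological types in a fixed 6-manifold are known when $b_1>0$: the manifold $L\#(S^1\times S^2)$ embeds in $\CC^3$ for every closed orientable $L$ \cite{EEMS}, and Keating \cite{Keating} used monodromy to build infinite families of monotone Lagrangians. We know of no earlier example of a projective threefold containing Lagrangian rational homology spheres of infinitely many diffeomorphism types.
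\end{Remark}

\begin{Remark}
There is a gap between symplectic and algebraic degenerations for surfaces too. Exactly one of the two families of Horikawa surfaces with $K^2=16$ has degenerations with only T-singularities, not all Du Val \cite{MNU}, yet the two families are symplectomorphic \cite{AAK}. However, by \cite{ES}, only finitely many Wahl singularities can fall into such a gap.
\end{Remark}

\begin{Remark}
Some condition on the degree is needed. A uniruled threefold contains no hyperbolic Lagrangian, by a theorem of Viterbo and Eliashberg \cite[Theorem 1.7.5]{EGH}, so $d(g)\geq 5$ for $g\geq 2$. Our proof uses approximation theorems and gives no explicit value of $d(g)$. We do not know whether $d(g)$ can be taken independent of $g$.
\end{Remark}

\subsection{Idea of proof}

We look for $L$ inside an affine hypersurface $\{F(t,x)=0\}\subset\CC\times\CC^3$, lying over an arc in the $t$-plane. Over the two ends of the arc we place real handlebodies. Over the middle we place a moving copy of the Heegaard surface $\Sigma$. The gluing map of the resulting Heegaard splitting is the monodromy of $\Sigma$ along the arc.

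To get infinitely many manifolds from one polynomial $F$, we arrange that $\Sigma$ persists over a planar domain with finitely many holes, and that the monodromies around the holes generate the mapping class group. We also surround one of the handlebodies by a loop with trivial monodromy. Dragging this handlebody around the holes then realises every mapping class by an \emph{embedded} arc.

These arcs become arbitrarily long, so we make no attempt to control symplectic parallel transport along them. We ask only that $L$ be totally real and polynomially convex. Both properties can be checked one fibre at a time, so the length of the arc is irrelevant. By an argument of Duval and Sibony \cite{DS}, $L$ is then Lagrangian for a K\"ahler form in the right class. This form depends on $L$, but Moser's theorem identifies all such forms.

\subsection{Outline}

In Section \ref{sct:admissible} we collect what we need about polynomial convexity. In Section \ref{sct:monodromy} we realise Dehn twists by loops of surfaces in $\CC^3$, and explain how to produce embedded arcs. In Section \ref{sct:hypersurfaces} we prove Theorem \ref{thm:main} and Corollary \ref{cor:nodes}. Finally, in Section \ref{sct:example}, we work out the Calabi--Yau example.

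\subsection{Notation}

We write $\Mod(\Sigma)$ for the orientation-preserving mapping class group of a closed oriented surface $\Sigma$, and $N_\delta(S)$ for the closed $\delta$-neighbourhood of $S\subset\CC^n$. A holomorphic function is \emph{real} if it commutes with complex conjugation.

\section{Admissible submanifolds}\label{sct:admissible}

\subsection{K\"ahler forms}

A compact set $K\subset\CC^n$ is \emph{polynomially convex} if, for each $z\notin K$, some polynomial $q$ satisfies $|q(z)|>\sup_K|q|$. We use the following standard facts \cite{Hormander,Stout}.
\begin{itemize}
\item Compact subsets of $\RR^n$ are polynomially convex. So is the zero set of a nonnegative smooth plurisubharmonic exhaustion of $\CC^n$.
\item A polynomially convex set $K$ has a basis of compact polynomially convex neighbourhoods. Any function holomorphic near $K$ is a uniform limit of polynomials on $K$ (Oka--Weil).
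\item Suppose $K_1,K_2$ are polynomially convex, and $q$ is a polynomial such that $q(K_1),q(K_2)$ lie in disjoint compact convex subsets of $\CC$. Then $K_1\cup K_2$ is polynomially convex (Kallin).
\end{itemize}

\begin{Definition}
A compact smooth submanifold $L\subset\CC^n$ without boundary is \emph{admissible} if it is polynomially convex and totally real, that is, $T_pL\cap iT_pL=0$ for all $p\in L$.
\end{Definition}

Part (a) of the next lemma is a special case of a theorem of Duval and Sibony \cite{DS}, and part (b) is also known (see \cite{LW}). We include the short proof.

\begin{Lemma}\label{lma:potential}
Let $L\subset\CC^n\subset\cp{n}$ be admissible.
\begin{enumerate}
\item[(a)] There is a K\"ahler form on $\cp{n}$, cohomologous to the Fubini--Study form, which pulls back to zero on $L$.
\item[(b)] Every submanifold sufficiently $C^\infty$-close to $L$ is admissible.
\end{enumerate}
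\end{Lemma}

\begin{proof}
Since $L$ is totally real, $r=\operatorname{dist}(\cdot,L)^2$ is smooth and strictly plurisubharmonic on a small tubular neighbourhood $U$. Fix a smaller neighbourhood $U'\Subset U$, and a cutoff function $\chi\geq 0$ which is compactly supported in $U$ and equal to $1$ on $U'$.

There are polynomials $q_1,\ldots,q_k$ with $\sum|q_j|^2<1/2$ on $L$ and $\sum|q_j|^2>2$ outside $U'$. Indeed, rescaled coordinates take care of the complement of a large ball. The rest of $\CC^n\setminus U'$ is compact, so polynomial convexity supplies finitely many further polynomials. We then take high powers. For $N\geq\max\deg q_j$ and small $a>0$, put
\[v=\tfrac1N\log\Big(\sum|q_j|^2+a(1+|z|^2)^N\Big).\]
Suitably normalised, $dd^cv$ extends to a K\"ahler form on $\cp{n}$ in the Fubini--Study class. We have $v<0$ on $L$ and $v>(\log 2)/N$ outside $U'$.

Choose a smooth convex function $\kappa\geq0$ which vanishes on $(-\infty,0]$, and is positive with slope $1$ on $[(\log 2)/N,\infty)$. Define
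\[\psi=\kappa(v)+\epsilon\chi r.\]
On $U'$ we have $dd^c\psi\geq\epsilon\,dd^cr>0$. Outside $U'$ we have $dd^c\psi=dd^cv+\epsilon\,dd^c(\chi r)$, which is positive for small $\epsilon$. Since $\psi-v$ is constant outside a compact set, $dd^c\psi$ extends to a K\"ahler form in the same class as $dd^cv$. Near $L$ we have $\psi=\epsilon r$. Therefore $d^c\psi$ vanishes along $L$, and $dd^c\psi$ pulls back to zero on $L$. This proves (a).

For (b), a nearby submanifold $L'$ is still totally real and still lies in $\{v<0\}$. Replace $r$ by $\operatorname{dist}(\cdot,L')^2$, which is $C^2$-close to $r$ on the support of $\chi$. The new function $\psi$ is a nonnegative plurisubharmonic exhaustion whose zero set is $L'$.
\end{proof}

\begin{Corollary}\label{cor:lagrangian}
Suppose a smooth hypersurface $X\subset\cp{4}$ contains an admissible 3-manifold $L\subset\CC^4$. Then $L$ admits a Lagrangian embedding in every smooth hypersurface of the same degree.
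\end{Corollary}

\begin{proof}
Restrict the form of Lemma \ref{lma:potential}(a) to $X$. It makes $L$ Lagrangian, and the straight line joining it to the Fubini--Study form consists of cohomologous K\"ahler forms. Now apply Moser's theorem. The same theorem shows that all smooth hypersurfaces of a given degree are symplectomorphic, because they form a connected family.
\end{proof}

\subsection{Fibring over an arc}

\begin{Lemma}\label{lma:arc}
Let $K\subset\CC\times\CC^n$ be a compact set whose projection to $\CC$ lies in an embedded compact arc $A$. If every fibre $K_a\subset\CC^n$ is polynomially convex, then so is $K$.
\end{Lemma}

\begin{proof}
Suppose $|q(a,x)|\leq\sup_K|q|$ for every polynomial $q$. An arc is polynomially convex, so $a\in A$. Choose a continuous function $h$ on $A$ with $h(a)=1$ and $|h|<1$ elsewhere. By Mergelyan's theorem, $h$ is a uniform limit of polynomials on $A$. Hence $|q(x)|\leq\sup_K|h^mq|$ for every $m$ and every polynomial $q$ on $\CC^n$. Letting $m\to\infty$, we see that $K_a$ is nonempty and that $|q(x)|\leq\sup_{K_a}|q|$. So $x\in K_a$.
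\end{proof}

\subsection{Equations}

\begin{Definition}
An \emph{equation} for an admissible surface $S\subset\CC^3$ is a holomorphic function $f$ on a neighbourhood of $S$, with $f=0$ and $df\neq0$ along $S$. A \emph{family of equations} $(f_t,S_t)$ consists of a smooth family of admissible surfaces $S_t$, together with equations $f_t$ which form a smooth function on a neighbourhood of $\{(t,x):x\in S_t\}$.
\end{Definition}

For $p\in S$, let $\nu_p$ be the complex line through $p$ which is Hermitian-orthogonal to the complex span of $T_pS$. The differential $df$ vanishes on this span. Therefore $f|_{\nu_p}$ has a simple zero at $p$.

\begin{Lemma}\label{lma:persist}
Let $(f_t,S_t)$ be a family of equations and let $T$ be a compact set of parameters. For every sufficiently small $\delta>0$ there is an $\epsilon>0$ with the following property. Suppose $t\in T$, and $h$ is holomorphic near $N_\delta(S_t)$ with $|h-f_t|<\epsilon$ on $N_\delta(S_t)$. Then:
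\begin{itemize}
\item for each $p\in S_t$, the function $h$ has exactly one zero on $\nu_p$ within distance $\delta/2$ of $p$;
\item these zeros form an admissible surface $S_t(h)$, which is a graph over $S_t$ and depends smoothly on $t$ and $h$;
\item if $S_t\subset\RR^3$ and $h$ is real, then $S_t(h)\subset\RR^3$.
\end{itemize}
\end{Lemma}

\begin{proof}
By compactness, if $\delta$ is small then $p$ is the only zero of $f_t$ in the closed disc of radius $\delta/2$ in $\nu_p$, for all $t\in T$ and $p\in S_t$. For small $\epsilon$, Rouch\'e's theorem gives a unique zero of $h$ in this disc, and this zero is simple. The implicit function theorem and the Cauchy estimates show that it depends smoothly on the data, and that $S_t(h)$ tends to $S_t$ in $C^\infty$ as $\epsilon\to0$, uniformly in $t$ and $h$. Admissibility follows from Lemma \ref{lma:potential}(b) and compactness of $T$. In the real case, conjugation preserves each disc, so it fixes the unique zero.
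\end{proof}

\section{Monodromy}\label{sct:monodromy}

\subsection{A real handlebody}

Write points of $\CC^3$ as $x=(x_1,u)$ with $u=(x_2,x_3)$. Choose $g$ disjoint closed unit discs, centred at $a_1,\ldots,a_g$, inside the open disc of radius $R$ in $\RR^2$. Let $P$ be the real polynomial given on $\RR^3$ by
\[P(x)=b\Big(x_1^2+(|u|^2-R^2)\prod_{j=1}^g(|u-a_j|^2-1)\Big),\]
where $b>0$ is so small that $P>-1/2$ on $\RR^3$. It is proper on $\RR^3$ and has $0$ as a regular value. The set
\[H=\{x\in\RR^3:P(x)\leq0\}\]
is a standard handlebody of genus $g$. Its boundary $\Sigma$ is admissible, with equation $P$.

Every closed orientable 3-manifold of Heegaard genus at most $g$ is obtained by gluing $H$ to its mirror image by some $\phi\in\Mod(\Sigma)$. We denote the result by $H\cup_\phi H$.

The group $\Mod(\Sigma)$ is generated by the Lickorish twists $\tau_1,\ldots,\tau_k$ \cite[Chapter 4]{FM}. Each of the curves defining them bounds a disc in $\RR^3$ whose interior is disjoint from $\Sigma$.

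\subsection{Realising Dehn twists}

Isotopies through admissible embeddings were studied in general by Forstneri\v{c} and Rosay \cite{FR}. The ones we need can be written down directly.

\begin{Lemma}\label{lma:twist}
For each $j$ there is a smooth family of embeddings $e_s\colon\Sigma\to\CC^3$, $s\in[0,1]$, with admissible images, such that $e_0$ is the inclusion and $e_1$ is a diffeomorphism of $\Sigma$ representing $\tau_j$.
\end{Lemma}

\begin{proof}
Every closed surface in $\RR^3$ is admissible, so we are free to begin with an isotopy of $\RR^3$ and to undo it at the end. Using the disc bounded by the twisting curve, we may therefore assume that
\[\Sigma\cap([0,1]\times\RR^2)=[0,1]\times(Z\sqcup Z').\]
Here $Z$ is the unit circle, the twisting curve is $\{1/2\}\times Z$, and $Z'$ is a closed 1-manifold lying outside the closed unit disc.

Since $SU(2)$ is simply-connected, there is a smooth map $M\colon[0,1]^2\to SU(2)$ such that:
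\begin{itemize}
\item $M(x_1,s)=I$ when $s=0$ and when $x_1$ is near $0$ or $1$;
\item $x_1\mapsto M(x_1,1)$ runs once around the subgroup $SO(2)$.
\end{itemize}
Define $e_s(x_1,u)=(x_1,M(x_1,s)u)$ on $[0,1]\times Z$, and let $e_s$ be the inclusion elsewhere. Then $e_1$ is the Dehn twist, provided we run around $SO(2)$ in the appropriate direction.

Consider the polynomial $x_2^2+x_3^2$. It has modulus at most $1$ on $M(x_1,s)Z$, and it takes real values greater than $1$ on $Z'$. So these two sets are disjoint, and $e_s$ is an embedding. Each of them is polynomially convex, being a complex-linear image of a compact subset of $\RR^2$. By Kallin's lemma, their union is polynomially convex. All other fibres of the real-valued coordinate $x_1$ on $e_s(\Sigma)$ lie in $\RR^2$. Hence $e_s(\Sigma)$ is polynomially convex by Lemma \ref{lma:arc}.

On the moving annulus, each tangent plane has a basis of the form $(1,*)$, $(0,w)$ with $w\neq0$. These vectors are independent over $\CC$, so $e_s(\Sigma)$ is totally real.
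\end{proof}

\begin{Lemma}\label{lma:loop}
For each $j$ there is a family of equations $(f^j_s,S^j_s)$, $s\in[0,1]$, equal to $(P,\Sigma)$ for $s$ near $0$ and $1$, such that the loop of surfaces $S_s^j$ has monodromy $\tau_j$.
\end{Lemma}

\begin{proof}
Take $e_s$ from Lemma \ref{lma:twist}. In oriented local coordinates on $\Sigma$, let $n_s$ be the unit vector in the direction of $\overline{\partial_1e_s\times\partial_2e_s}$, where $\times$ is the complex-bilinear cross product. This does not depend on the coordinates, and $\partial_1e_s,\partial_2e_s,n_s$ is a complex basis of $\CC^3$. With the boundary orientation on $\Sigma$, the vector $n_0$ is the outward real unit normal, and $n_1=n_0\circ e_1$.

Let $W\subset\RR^3$ be a compact tubular neighbourhood of $\Sigma$. Take it so thin that $P$ has positive derivative along its normal segments, and that
\[\Phi_s(p+y\,n_0(p))=e_s(p)+y\,n_s(p)\]
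is a totally real embedding $W\to\CC^3$ for every $s$. Note that $\Phi_0$ is the inclusion and that $\Phi_1$ is a diffeomorphism of $W$ which preserves $y$.

Approximate $\Phi$ in $C^\infty$ on $[0,1]\times W$ by a polynomial map $\widetilde\Phi$. After a small correction, linear in $s$, we may assume that $\widetilde\Phi_0$ is the identity and that $\widetilde\Phi_1$ has real coefficients. Each $\widetilde\Phi_s\colon\CC^3\to\CC^3$ is injective on $W$ and has invertible derivative along $W$. By compactness, all of them are biholomorphic onto their images on one complex neighbourhood of $W$. The surfaces $\widetilde\Phi_s(\Sigma)$ are admissible by Lemma \ref{lma:potential}(b). So
\[(f_s,S_s)=(P\circ\widetilde\Phi_s^{-1},\ \widetilde\Phi_s(\Sigma))\]
is a family of equations starting at $(P,\Sigma)$.

It remains to close up the loop. On a smaller tubular neighbourhood $W'$ of $\Sigma$, the function $f_1$ is real and $C^1$-close to $P\circ\Phi_1^{-1}$. Therefore both $f_1$ and $P$ have positive derivative along each normal segment of $W'$, and both change sign on it. The same holds for $(1-\mu)f_1+\mu P$ with $\mu\in[0,1]$. The real zero sets of these functions are graphs over $\Sigma$. They give a family of equations from $(f_1,S_1)$ to $(P,\Sigma)$.

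Concatenate the two families, reparametrising so that each is stationary near its ends. The monodromy is close to $e_1$, so it represents $\tau_j$.
\end{proof}

\subsection{Pushing a disc}

The next observation is the reason that finitely many loops suffice. It is point-pushing, and the way we use it is related to partial conjugation of Lefschetz fibrations \cite{AurouxStable}.

\begin{Lemma}\label{lma:push}
Let $\widehat B$ be a compact connected oriented surface, and let $\Delta$ be a closed disc in its interior. Let $\alpha_0$ be an embedded arc from $a\in\partial\Delta$ to $a'\in\partial\widehat B$, otherwise disjoint from $\Delta\cup\partial\widehat B$. Then every homotopy class of paths from $a$ to $a'$ in $\widehat B$ contains an embedded arc which agrees with $\alpha_0$ near its ends and is otherwise disjoint from $\Delta\cup\partial\widehat B$.
\end{Lemma}

\begin{proof}
Let $\ell$ be a loop based at $a$. Shrink $\Delta$, carry it around $\ell$, and return it to its original position. By isotopy extension, we obtain an isotopy $\Psi_s$ of $\widehat B$, fixed near the boundary, such that $\Psi_0$ is the identity, $\Psi_1$ is the identity near $\Delta$, and the track of $a$ is homotopic to $\ell$. The arc $\Psi_1(\alpha_0)$ has the required properties and is homotopic to $\ell^{-1}$ followed by $\alpha_0$.
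\end{proof}

\section{Hypersurfaces}\label{sct:hypersurfaces}

We use coordinates $(t,x)\in\CC\times\CC^3$. All choices in Sections \ref{sct:base} and \ref{sct:equation} are made before the 3-manifold is specified.

\subsection{The base}\label{sct:base}

Put $c=2k+2$. Let $\Theta\subset\CC$ be the graph formed by:
\begin{itemize}
\item the real interval $[0,c]$;
\item the unit circle;
\item for $j=1,\ldots,k$, the boundary $\gamma_j$ of the square with vertices $2j$, $2j+1$, $2j+1+i$, $2j+i$.
\end{itemize}
We define a family of equations $(f_t,S_t)$ over a neighbourhood of $\Theta$. At a point $t=2j+s+iy$ near the top edge of $\gamma_j$, with $s\in[0,1]$, we take $(f^j_s,S^j_s)$ from Lemma \ref{lma:loop}. Everywhere else we take $(P,\Sigma)$. The monodromy is trivial around the unit circle, and is $\tau_j^{\pm1}$ around $\gamma_j$.

Apply Lemma \ref{lma:persist} over a compact neighbourhood of $\Theta$. By compactness, we may take $\delta$ so small that each $N_{2\delta}(S_t)$, $t\in\Theta$, lies in a compact polynomially convex set near which $f_t$ is holomorphic. Let $\epsilon$ be the corresponding constant.

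For each $t_0\in\Theta$, the Oka--Weil theorem gives a polynomial which is within $\epsilon/3$ of $f_t$ on $N_\delta(S_t)$ for all $t$ close to $t_0$. Patch finitely many of these polynomials using a partition of unity in $t$. We obtain a continuous family of polynomials $Q_t\in\CC[x]$, of bounded degree, with
\[|Q_t-f_t|<\epsilon/3\quad\text{on }N_\delta(S_t),\qquad t\in\Theta.\]
We may take $Q_t=P$ on $[0,c]$ and on the unit circle, because $f_t=P$ near these sets.

\subsection{The equation of the hypersurface}\label{sct:equation}

Choose $0<\eta<\min(\epsilon/3,1/2)$ such that $P|_{\RR^3}$ has no critical values in $[-\eta,\eta]$. Let $D_0$ and $D_1$ be the closed discs with diameters $[-1/2,\eta]$ and $[c-\eta,c+1/2]$ respectively. Put
\[K=\Theta\cup\overline\Theta\cup D_0\cup D_1,\]
where $\overline\Theta$ is the complex conjugate of $\Theta$. Extend $Q_t$ to $\overline\Theta$ by conjugating its coefficients. Now define, for $t\in K$,
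\[F^0(t,x)=\begin{cases}
P(x)-t & \text{if } t\in D_0,\\
P(x)-(c-t) & \text{if } t\in D_1,\\
Q_t(x)-\eta & \text{otherwise.}
\end{cases}\]
This is a polynomial in $x$ whose coefficients are continuous on $K$ and holomorphic in the interior of $K$.

The complement of $K$ has finitely many components. By the rational form of Mergelyan's theorem \cite[Chapter II]{Gamelin}, each coefficient is a uniform limit on $K$ of rational functions with poles outside $K$. Since $F^0$ commutes with conjugation, we may average the approximations with their conjugates. This gives
\[F(t,x)=G(t,x)/q(t),\]
where $G$ and $q$ are real polynomials and $q$ has no zeros on $K$. We can make $F$ as close as we like to $F^0$ on $K\times\mathbb{B}$, for any fixed ball $\mathbb{B}\subset\CC^3$. We take the approximation good enough that the following two conditions hold.

\begin{enumerate}
\item[(A)] For $t\in\Theta$ we have $|F(t,\cdot)-f_t|<\epsilon$ on $N_\delta(S_t)$.
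\item[(B)] On $H^+=\{x\in\RR^3:P(x)\leq\eta/2\}$ there are smooth real-valued functions $P_0,P_1$, close to $P$ in $C^\infty$, such that
\[F(P_0(x),x)=0=F(c-P_1(x),x).\]
\end{enumerate}

Condition (A) can be achieved because $|F^0(t,\cdot)-Q_t|\leq\eta<\epsilon/3$ for $t\in\Theta$. Condition (B) follows from the Cauchy estimates and the implicit function theorem, because $P(H^+)$ lies in the interior of $D_0$ and $c-P(H^+)$ lies in the interior of $D_1$. In (B), we require $P_i$ to be so close to $P$ that $\{P_i\leq0\}$ is a small perturbation of $H$, and that its boundary is a normal graph over $\Sigma$ of height less than $\delta/2$.

Set $d(g)=\deg G$, and fix $d\geq d(g)$. Conditions (A) and (B) survive a small perturbation of $G$ among real polynomials of degree at most $d$. The discriminant does not vanish identically on real forms of degree $d$. We may therefore assume that $G=0$ defines a smooth hypersurface $X\subset\cp{4}$ of degree $d$.

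\subsection{The Lagrangians}

By continuity, the inequality in (A) holds for all $t$ in a neighbourhood of $\Theta$. Over this neighbourhood, Lemma \ref{lma:persist} gives a smooth family of admissible surfaces
\[S'_t=S_t(F(t,\cdot)),\qquad \{t\}\times S'_t\subset X.\]
Normal projection identifies it with the family $S_t$, so it has the same monodromy.

Condition (B) gives two handlebodies in $X\cap\RR^4$, namely
\[H_0=\{(P_0(x),x):P_0(x)\leq0\},\qquad H_1=\{(c-P_1(x),x):P_1(x)\leq0\}.\]
They lie over $[-1/2,0]$ and $[c,c+1/2]$ respectively. The uniqueness in Lemma \ref{lma:persist} shows that $S'_t=\{P_0=t\}$ for real $t$ near $0$, and that $S'_t=\{P_1=c-t\}$ for real $t$ near $c$. The normal projections $\partial H_i\to\Sigma$ extend to diffeomorphisms $H_i\to H$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $B\subset\CC$ be a thin compact thickening of $\Theta$ over which $S'_t$ is defined. Choose it so that $\Theta$ meets $\partial B$ exactly at $0$ and $c$, and so that $B$ misses $[-1/2,0)$ and $(c,c+1/2]$. The hole of $B$ inside the unit circle is a closed disc $\Delta$. It contains $[-1/2,0]$ and has $0$ on its boundary. Put $\widehat B=B\cup\Delta$.

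The family $S_t$ is constant near $\partial\Delta$, so it extends to a $\Sigma$-bundle over $\widehat B$. The monodromies of this bundle around the loops $\gamma_j$ generate $\Mod(\Sigma)$.

Let $\phi\in\Mod(\Sigma)$. Apply Lemma \ref{lma:push} with $\alpha_0=[0,c]$. We obtain an embedded arc $\alpha\subset B$ from $0$ to $c$, agreeing with $[0,c]$ near its ends, along which the transport from $S_0=\Sigma$ to $S_c=\Sigma$ is $\phi$. Define
\[L=H_0\ \cup\ \bigcup_{t\in\alpha}\big(\{t\}\times S'_t\big)\ \cup\ H_1\ \subset X.\]
Near $t=0$ this set is the graph of $P_0$, and near $t=c$ it is the graph of $c-P_1$. So $L$ is a smooth closed 3-manifold, and by construction it is diffeomorphic to $H\cup_\phi H$.

The manifold $L$ is totally real. This is clear on $H_0\cup H_1\subset\RR^4$. Over $\alpha$, each tangent space is spanned by a totally real plane in $\ker dt$ and one vector on which $dt\neq0$.

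The manifold $L$ is also polynomially convex. It projects into
\[[-1/2,0]\cup\alpha\cup[c,c+1/2],\]
which is an embedded arc. Each fibre is either one of the admissible surfaces $S'_t$ or a compact subset of $\RR^3$, so Lemma \ref{lma:arc} applies.

Thus $L$ is admissible. By Corollary \ref{cor:lagrangian}, $H\cup_\phi H$ has a Lagrangian embedding in every smooth hypersurface of degree $d$. Since $d(g)$ was chosen independently of $\phi$, the theorem follows.
\end{proof}

\subsection{Link with degenerations}

\begin{proof}[Proof of Corollary \ref{cor:nodes}]
A spherical space form is Seifert fibred over $S^2$ with at most three exceptional fibres, so it has Heegaard genus at most two. By Theorem \ref{thm:main} and Weinstein's neighbourhood theorem, a neighbourhood of the zero-section of $T^*(S^3/\Gamma)$ embeds in $X$ for every $\Gamma$.

A stable degeneration of $X$ is a projective semi-log-canonical threefold with ample canonical class and volume $K_X^3$. Such threefolds form a bounded family \cite[Theorem 1.1]{HMX}. By generic topological triviality of stratified families \cite{Verdier}, only finitely many local fundamental groups occur at their points.

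A nontrivial element of $\Gamma$ has no eigenvalue $1$. Therefore $\Gamma$ acts freely on the link $S^2\times S^3$ of the ordinary double point, and the local fundamental group of $N_\Gamma$ is $\Gamma$. So $|\Gamma|$ is bounded. This leaves finitely many conjugacy classes of subgroups of $SO(4)$.
\end{proof}

\section{A Calabi--Yau example}\label{sct:example}

In this section parallel transport is affine, and we can follow it directly. The Lagrangians are matching cycles in the sense of \cite{AMP}, built from Morse--Bott thimbles as in \cite{SW}.

\subsection{The threefold}

The fibration $C\to\cp{1}$ has twenty singular fibres, each irreducible with one node. Let $c_1,\ldots,c_{20}$ be the critical values. In terms of the twists $T_1,\ldots,T_5$ about the standard chain of curves, the monodromy factorisation is
\[(T_1T_2T_3T_4T_5^2T_4T_3T_2T_1)^2=1;\]
compare \cite[Section 2.3]{AurouxHorikawa}. The bracketed word is the hyperelliptic involution, and the $T_i$ generate the mapping class group. After numbering the $c_j$ accordingly, we have a closed disc $\Delta\subset\cp{1}$ such that:
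\begin{itemize}
\item $\Delta$ contains $c_1,\ldots,c_{10}$ in its interior, and no other critical values;
\item the monodromy around $\partial\Delta$ acts on $H_1(C_t;\ZZ)$ as $-1$;
\item the monodromies around $c_{11},\ldots,c_{20}$ generate $Sp_4(\ZZ)$.
\end{itemize}

Let $\pi\colon J\to\cp{1}$ be the relative compactified Jacobian \cite{AK}; Calabi--Yau threefolds of this kind were studied by Saito \cite{Saito}. It is smooth and projective. The critical locus of $\pi$ over $c_j$ is an elliptic curve $E_j$, near which $\pi$ has the local form $xy$. The Hodge bundle of $C\to\cp{1}$ is $\mathcal{O}(1)^{\oplus2}$. So $K_{J/\cp{1}}=\pi^*\mathcal{O}(2)$, and $K_J$ is trivial. The fibration $\pi$ has a section and its vanishing cycles span the first homology of the fibre, so $J$ is simply-connected.

A smooth fibre of $\pi$ is the torus $H_1(C_t;\RR)/H_1(C_t;\ZZ)$. Locally constant elements of $H_1(C_t;\RR)$ define holomorphic fibrewise translations, which we call \emph{flat translations}.

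Let $v_j$ be the vanishing cycle at $c_j$. Over a small disc about $c_j$, the monodromy-invariant flat translations contain the 3-torus $G_j=v_j^\perp\otimes\RR/\ZZ$. Its action extends over the singular fibre, where $G_j$ is the maximal compact subgroup of the generalised Jacobian. The circle generated by $v_j$ fixes $E_j$ pointwise, and the quotient of $G_j$ by this circle acts simply transitively on $E_j$.

\subsection{An invariant symplectic form}

\begin{Lemma}\label{lma:form}
There are disjoint small closed discs $U_j$ about the $c_j$, and a symplectic form $\Omega$ on $J$, such that:
\begin{enumerate}
\item $\Omega$ tames the complex structure, is K\"ahler near the singular fibres, and is isotopic to a K\"ahler form;
\item $\Omega$ is $G_j$-invariant over a neighbourhood of $U_j$;
\item $\Omega$ is invariant under flat translations over the complement of $\bigcup U_j$.
\end{enumerate}
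\end{Lemma}

\begin{proof}
All cutoff functions below are pulled back from $\cp{1}$. Start with a K\"ahler form $\omega$. Over a small disc about $c_j$, its $G_j$-average is a K\"ahler form $\omega+d\beta_j$. Put $\omega_1=\omega+\sum d(\rho_j\beta_j)$, where $\rho_j$ is supported in that disc and equals $1$ near a smaller disc $U_j$.

Over the regular values, let $\Av$ denote averaging over flat translations. It commutes with $d$ and is the identity on invariant forms. The inclusion of the invariant forms into all forms is a quasi-isomorphism: this is true over discs, and both are complexes of fine sheaves on the base. Therefore $\Av$ acts as the identity on cohomology, and $\Av\omega_1=\omega_1+d\beta$ for some $\beta$.

Over a punctured neighbourhood of $U_j$, the form $d\beta$ is $G_j$-invariant. So $\beta$ differs from its $G_j$-average by a closed form of average zero, which is exact. After subtracting a global exact form, we may therefore assume that $\beta$ is $G_j$-invariant over a slightly smaller punctured neighbourhood of $U_j$. Put $\omega_2=\omega_1+d(\rho\beta)$, where $\rho$ vanishes near the $c_j$ and equals $1$ outside $\bigcup U_j$.

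The form $\omega_2$ is cohomologous to $\omega$, satisfies (2) and (3), and is K\"ahler near the singular fibres. On each smooth fibre it restricts to a convex combination of K\"ahler forms. Let $\sigma$ be an area form on $\cp{1}$. By compactness, $\Omega=\omega_2+N\pi^*\sigma$ tames the complex structure for large $N$ (the Thurston--Gompf argument \cite{Gompf}). The straight line from $\Omega$ to the K\"ahler form $\omega+N\pi^*\sigma$ consists of cohomologous taming forms, so Moser's theorem gives (1).
\end{proof}

\subsection{The lens spaces}

\begin{proof}[Proof of Theorem \ref{thm:cy}]
It suffices to work with $\Omega$. Its restriction to a smooth fibre outside $\bigcup U_j$ is translation-invariant. Its class is invariant under $Sp_4(\ZZ)$, so it is a multiple of the intersection form of $C_t$.

We may assume that $\partial\Delta$ misses the $U_j$. Choose an embedded arc from $c_1$ to $c_{20}$ which meets $U_1$ and $U_{20}$ in radii, misses the other $U_j$, and crosses $\partial\Delta$ once, at a point $a$. Let $v,v'\in H_1(C_a;\ZZ)$ be the vanishing cycles coming from its two ends.

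Let $\widehat B$ be the complement of the interiors of $U_{11},\ldots,U_{20}$. Up to sign, the monodromy representation extends across $\Delta$ and maps $\pi_1(\widehat B)$ onto $Sp_4(\ZZ)/\pm1$. By Lemma \ref{lma:push}, we can change the part of the arc outside $\Delta$, keeping it embedded, so as to replace $v'$ by $\pm Mv'$ for any $M\in Sp_4(\ZZ)$. This group is transitive on primitive vectors. Complete $v$ to a basis $v,w$ of a primitive Lagrangian sublattice $\Lambda$. Given coprime $p,q$ with $p\geq1$, we can then choose the arc $\alpha$ so that
\[v'=\pm(qv+pw).\]

We have $\Lambda\subset v^\perp\cap(v')^\perp$. Hence the 2-torus $T_\Lambda=\Lambda\otimes\RR/\ZZ$ acts over a neighbourhood of the whole of $\alpha$. It preserves $\Omega$ and $\pi$, so it commutes with symplectic parallel transport.

The part of $\alpha$ from $a$ to $c_1$ defines a Morse--Bott thimble. This is a smooth disc bundle over $E_1$, on which $\Omega$ is the pullback of $\Omega|_{E_1}$ \cite[Section 2]{Perutz}. Over $U_1$ the thimble and its projection to $E_1$ are $G_1$-equivariant. Its intersection with a smooth fibre there is a circle bundle over $E_1$. The circle generated by $v$ acts freely on this bundle and trivially on $E_1$, so its orbits are the fibres. Since $G_1$ is transitive on $E_1$, the circle bundle is a single $G_1$-orbit.

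Outside the $U_j$, parallel transport commutes with all flat translations. Therefore the boundary $V\subset\pi^{-1}(a)$ of the thimble is a translate of the 3-torus $v^\perp\otimes\RR/\ZZ$. In the same way, the other end of $\alpha$ gives a thimble whose boundary $V'$ is a translate of $(v')^\perp\otimes\RR/\ZZ$.

Since $v$ and $v'$ are linearly independent, $V\cap V'$ is nonempty. Choose a $T_\Lambda$-orbit $T\subset V\cap V'$. It is a union of fibres of $V\to E_1$, lying over an embedded circle in $E_1$. The part of the first thimble over this circle is a Lagrangian solid torus, with boundary $T$ and meridian $v$. Likewise, the second thimble contains a Lagrangian solid torus with boundary $T$ and meridian $v'$.

The two solid tori lie over the two halves of the embedded arc $\alpha$, so they meet only in $T$. Near $T$, their union is the smooth submanifold swept out by parallel transport of $T$. The union is therefore an embedded Lagrangian with a genus one Heegaard splitting whose meridians are $v$ and $qv+pw$. This is the lens space $L(p,q)$.
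\end{proof}

\end{document}
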